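\documentclass[a4paper,12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\newcommand{\pl}{\preccurlyeq}
\newcommand{\im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{con}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Gukov--Manolescu Conjecture for Positive Knots]{Radial Limits and the Gukov--Manolescu Conjecture for Positive Knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gukov and Manolescu conjectured that the loop expansion of the colored Jones polynomials of a knot comes from a two-variable series with integer coefficients. We prove this, in the sense of radial asymptotics, for every positive knot, whether or not it is fibered or alternating. The series is the stability series of the colored Jones polynomials, and its radial limits at roots of unity give the ADO invariants. For positive knots we also show that the loop expansion holds uniformly over all colors. For every other $A$-adequate knot, the stability series vanishes to infinite order at every root of unity.
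\end{abstract}

\maketitle

\section{Introduction}

Near a root of unity, the colored Jones polynomials $J_n(q)$ of a knot $K$ are governed by its Alexander polynomial $\Delta$. This was predicted at $q=1$ by Melvin, Morton, and Rozansky. We let $n$ be the dimension of the color, with $J_n=1$ for the unknot and $J_2=q+q^3-q^4$ for the positive trefoil. We take $\Delta(x)=\Delta(1/x)$ and $\Delta(1)=1$. The precise statement is as follows.

\begin{thm}[Loop expansion]\label{loop}
Let $\zeta$ be a root of unity of order $p$. There are unique functions $R_\ell=R_{\zeta,\ell}\in\C[x^{\pm1},\Delta(x^p)^{-1}]$ such that, for every $n\geq1$,
\[
J_n(\zeta e^{-h})=\sum_{\ell\geq0}R_\ell(\zeta^ne^{-nh})\,h^\ell\qquad\text{in }\C[[h]].
\]
Moreover $R_0(x)=\mathrm{ADO}_\zeta(x)/\Delta(x^p)$, where $\mathrm{ADO}_\zeta$ is the Akutsu--Deguchi--Ohtsuki polynomial with its variable suitably normalized, and $\mathrm{ADO}_1=1$.
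\end{thm}

For $\zeta=1$ this is due to Bar-Natan and Garoufalidis \cite{bg} and Rozansky \cite{roz}. For general $\zeta$, the leading term was found by Willetts \cite{wil} and the full expansion by Garoufalidis and Wheeler (\cite{gw}, Theorem 1.3 and Corollary 1.5). These formal series are expected to be the radial expansions of a single series that converges in the unit disc.

\begin{con}\label{gmcon}
For every knot $K$ there is a Laurent series $f_K(x,q)=\sum_jf_j(q)x^j$ in $x$, whose coefficients $f_j\in\Z((q))$ converge for $0<|q|<1$, with the following properties.
\begin{itemize}
\item[(i)] With $x=q^n$, it satisfies the linear recurrences of the sequence $J_n$.
\item[(ii)] Coefficientwise in $x$, we have $f_K(x,e^{-h})\sim\sum_\ell R_{1,\ell}(x)h^\ell$ as $h\to0^+$.
\item[(iii)] Coefficientwise in $x$, its radial limit at a root of unity $\zeta$ of order $p$ is $\mathrm{ADO}_\zeta(x)/\Delta(x^p)$.
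\end{itemize}
\end{con}

Parts (i) and (ii) come from Gukov and Manolescu (\cite{gm}, Conjectures 1.5 and 1.6), whose series $F_K$ is $\frac12(x^{1/2}-x^{-1/2})(f_K(x,q)+f_K(1/x,q))$. Part (iii) was proposed by Gukov, Hsin, Nakajima, Park, Pei, and Sopenko \cite{ghn} (see also \cite{cgp}, Conjecture 1.1).

\begin{rem}
In \cite{gm} the passage from the loop expansion to $f_K$ is described as a Borel resummation. Like Park (\cite{p1}, Conjecture 1), we read it as an equality of expansions in $h$, and we make no claim about Borel summability. The variable $q$ of \cite{gm} is the inverse of ours, so our positive knots correspond to their negative knots.
\end{rem}

Gukov and Manolescu constructed $F_K$ for torus knots. They noticed that for one chirality it comes from the stability series of Garoufalidis and L\^e \cite{gl2}, which describes $J_n$ as $n\to\infty$. Park proved (ii) for closures of positive braids \cite{p1} and of homogeneous braids \cite{p2}. In these cases the $f_j$ are Laurent polynomials, which is possible only if $\Delta$ is monic. Otherwise infinite series occur, and even the existence of their radial limits is in question. Such series were computed experimentally for double twist knots in \cite{p1}. For a class of arborescent links, the first coefficient of the stability series is a product of theta and false theta functions \cite{os}. Orland, San Mart\'in Su\'arez, Saunders-A'Court, and Svoboda \cite{osss} studied $F_K$ for non-fibered knots that are, in our convention, strongly quasipositive. They report that (ii) and (iii) fail for their series for four such knots with twelve crossings.

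In this paper we prove Conjecture \ref{gmcon} for all positive knots, that is, for all knots having a diagram without negative crossings. The same argument determines the radial expansions of the stability series of every $A$-adequate knot. The difficulty is that the loop expansion describes $J_n$ when $|q^n|$ is near $1$, whereas the stability series describes it when $q^n$ is near $0$. We connect the two ranges by analytic continuation in the color. To this end we write $J_n$ as a sum of rational functions of $q^n$ with Gaussian weights. We then show that a truncation of this sum grows only polynomially in $1/h$ on a fixed complex domain which meets both ranges.

Section 2 contains the precise statements. In Section 3 we derive the expansion in rational functions and estimate its terms at the points $q^n$. The theorems are proved in Section 4.

\section{Statement of Results}

\begin{rem}
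Throughout, $\zeta$ is a fixed root of unity of order $p$, and $h>0$ is sufficiently small. Constants, denoted by $C$ or implied, may depend on the knot diagram and on $\zeta$. They never depend on $h$, on $n$, or on summation indices. We write $[x^j]$ for the coefficient of $x^j$ at $x=0$, and $O(h^\infty)$ for a quantity that is $O(h^L)$ for every $L$.
\end{rem}

Let $D$ be a diagram of $K$ with $c\geq1$ crossings, of which $c_-$ are negative. Let $s$ be the number of circles obtained by giving each crossing its Kauffman $A$-smoothing, and put $b:=c-s+1$. The diagram is \emph{$A$-adequate} if no crossing joins one of these circles to itself. Positive diagrams and reduced alternating diagrams have this property. For any $D$ we define $\widehat J_n$ by
\begin{equation}\label{norm}
J_n(q)=(-q^{1/2})^{b(n-1)}q^{-c_-(n^2-1)/2}\,\widehat J_n(q).
\end{equation}
The $A$-smoothing differs from Seifert's smoothing exactly at the negative crossings. Hence $b\equiv c_-\pmod2$, and so $\widehat J_n\in\Z[q^{\pm1}]$.

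We first need the stability series in an analytic form. For alternating knots, its existence as a formal series is proved in \cite{gl2}.

\begin{prop}\label{stab}
There are unique $\Phi_0,\Phi_1,\ldots\in\Z((q))$, convergent for $0<|q|<1$, with the following property. For all $\rho<1$ and $L\geq0$ there is a constant $C$ such that
\begin{equation}\label{stabeq}
\Big|\widehat J_n(q)-\sum_{j<L}\Phi_j(q)q^{nj}\Big|\leq|q|^{nL-C}\qquad(n\geq1,\ 0<|q|\leq\rho).
\end{equation}
\end{prop}

For an $A$-adequate diagram, $\Phi_0$ is the \emph{tail} of the colored Jones polynomial. If $D$ is positive, then $b=2g$, where $g$ is both the genus of $K$ and the top degree of $\Delta$ \cite{cr}. In this case we put
\[
f_K(x,q)=\sum_{j\geq g}f_j(q)x^j:=(x/q)^g\sum_{j\geq0}\Phi_j(q)x^j.
\]
By \eqref{stabeq}, $f_K(q^n,q)$ is the asymptotic expansion of $J_n(q)$ as $n\to\infty$, so $f_K$ depends only on $K$.

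\begin{thm}\label{main}
Let $K$ be a positive knot.
\begin{itemize}
\item[(a)] Suppose that $\sum_{j=0}^ra_j(q^n,q)J_{n+j}(q)=a(q^n,q)$ for all $n\geq1$, where $a$ and the $a_j$ are Laurent polynomials. Then $\sum_ja_j(x,q)f(q^jx)=a(x,q)$ holds for $f(x)=f_K(x,q)$ and for $f(x)=f_K(1/x,q)$.
\item[(b)] For every root of unity $\zeta$, all $R_{\zeta,\ell}$ are $O(x^g)$ at $x=0$. For every $j\geq g$ we have
\[
f_j(\zeta e^{-h})\sim\sum_{\ell\geq0}\big([x^j]R_{\zeta,\ell}(x)\big)h^\ell\qquad(h\to0^+).
\]
\end{itemize}
In particular, Conjecture \ref{gmcon} holds for $K$.
\end{thm}

Garoufalidis and L\^e \cite{gl1} showed that the loop expansion at $\zeta=1$ is a true asymptotic expansion when $nh$ is small. For positive knots, no restriction on the color is needed at any root of unity.

\begin{thm}\label{unif}
Let $K$ be a positive knot and $q=\zeta e^{-h}$. For every $L$, we have
\[
\sup_{n\geq1}\ |q|^{-gn}\Big|J_n(q)-\sum_{\ell<L}R_{\zeta,\ell}(q^n)h^\ell\Big|=O(h^L).
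\]
\end{thm}

The remaining diagrams behave quite differently.

\begin{thm}\label{van}
If $c_->0$, then $\Phi_j(\zeta e^{-h})=O(h^\infty)$ for every $j$ and every root of unity $\zeta$.
\end{thm}

Taking $\zeta=1$ and the lowest power of $x$ in Theorems \ref{main} and \ref{van} gives the following.

\begin{cor}
Let $D$ be an $A$-adequate knot diagram. If $D$ is positive, then $\lim_{q\to1^-}\Phi_0(q)$ is the reciprocal of the leading coefficient of $\Delta$. Otherwise this limit is $0$.
\end{cor}

\begin{exmp}
The positive knot $5_2$ has $\Delta=2x-3+2x^{-1}$. Its tail is the false theta function $\sum_{m\geq0}(-1)^mq^{m(m+1)/2}$, which indeed tends to $\frac12$. The positive knot $9_{49}$ is neither alternating nor fibered, and it has $\Delta=3x^2-6x+7-6x^{-1}+3x^{-2}$. By Theorem \ref{main}, its integer series $f_2,f_3,f_4$ tend to $\frac13,\frac23,\frac59$ as $q\to1^-$.
\end{exmp}

\section{Definitions and Useful Formulas}

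Let $0<|q|<1$. Choose $A$ with $A^{-4}=q$, and put $v^{1/2}:=A^{-1}$, so that $q=v^2$. We write
\[
(w;q)_m:=\prod_{l=0}^{m-1}(1-wq^l),\qquad\{m\}:=v^m-v^{-m},\qquad[m]:=\frac{\{m\}}{\{1\}},
\]
and we form $[m]!$ and $\qb{m}{j}$ from $[m]$ as usual. We always set $N:=n-1$.

We use the Kauffman bracket $\langle\cdot\rangle$ of colored trivalent graphs. An edge of color $m$ consists of $m$ strands carrying the Jones--Wenzl projector $\Pi_m$. The following facts can be found in \cite{lic}, Chapters 13--14, and in \cite{mv}.
\begin{itemize}
\item[(S1)] A circle of color $m$ has value $d_m=(-1)^m[m+1]$. A circle of color $N$ around an edge of color $j$ acts by the scalar $(-1)^N\{n(j+1)\}/\{j+1\}$.
\item[(S2)] A vertex with colors $(N_1,N_2,N_3)=(\alpha+\gamma,\alpha+\beta,\beta+\gamma)$ consists of three bundles of $\alpha$, $\beta$, and $\gamma$ arcs. With $S=\alpha+\beta+\gamma$, the theta graph has value
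\[
\theta(N_1,N_2,N_3)=(-1)^S\frac{[S+1]!\,[\alpha]!\,[\beta]!\,[\gamma]!}{[N_1]!\,[N_2]!\,[N_3]!}.
\]
\item[(S3)] A crossing of two edges of color $N$ equals
\[
(-1)^NA^{N(N+2)}\sum_{k=0}^N(-1)^kq^{k(k+1)/2}\frac{d_{2k}}{\theta(N,N,2k)}\,\mathsf H_k,
\]
where $\mathsf H_k$ is the $A$-smoothing with a rung of color $2k$ joining its two arcs.
\end{itemize}

For $k=(k_1,\dots,k_c)\in\Z_{\geq0}^c$, put
\[
|k|:=\sum_ek_e,\qquad\kappa:=1+\max_ek_e,\qquad T(k):=\sum_e\frac{k_e(k_e+1)}2\geq\frac{\kappa(\kappa-1)}2.
\]
For $n\geq\kappa$, let $\Gamma_k$ be the planar graph formed by the $s$ circles, colored $N$, together with a rung of color $2k_e$ at the $e$-th crossing. Set
\begin{equation}\label{Z}
Z_k(n):=\frac{\langle\Gamma_k\rangle}{d_N}\prod_{e=1}^c\frac{d_{2k_e}}{\theta(N,N,2k_e)}.
\end{equation}
Such graphs are a standard tool in the study of tails (see e.g.\ \cite{arm}). We determine their dependence on $n$ by encircling, in the spirit of \cite{mas}.

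\begin{prop}\label{rat}
For every $k$ there is a rational function
\begin{equation}\label{G}
G_k(x)=\frac{B_k(x)}{\prod_{e=1}^c(xq^{-k_e};q)_{2k_e+1}}
\end{equation}
such that $G_k(q^n)=(-v)^{-bN}Z_k(n)$ for all $n\geq\kappa$. Here $B_k$ is a polynomial of degree at most $2|k|+s-1$, with coefficients holomorphic in $|A|>1$. We have $G_k(1/x)=\pm x^bG_k(x)$ and
\begin{equation}\label{exp}
\widehat J_n(q)=\sum_{k:\,\kappa\leq n}(-1)^{|k|}q^{T(k)}G_k(q^n).
\end{equation}
\end{prop}

\begin{proof}
By a \emph{hook} we mean a single strand that comes from the side of an edge of color $N$, passes once around it, and returns. For $j\leq N$, let $\mathsf Y_j$ be the vertex with colors $(N,N,2j)$. Let $\mathsf Y_j'$ be the edge with $j$ consecutive hooks whose ends are attached to $\Pi_{2j}$. We claim that
\begin{equation}\label{hook}
\mathsf Y_j'\doteq\{N\}\{N-1\}\cdots\{N-j+1\}\,\mathsf Y_j,
\end{equation}
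where $\doteq$ denotes equality up to a signed power of $A$ that does not depend on $N$.

Assume \eqref{hook} for some $j<N$, and apply it to the first $j$ hooks of $\mathsf Y'_{j+1}$. The last hook has one leg in front of the plane of $\mathsf Y_j$ and one behind it. It can therefore be slid into the middle of the vertex, where it surrounds only the $m=N-j$ strands that run straight through. This creates a braid next to $\Pi_{2j+2}$, which is absorbed as a signed power of $A$ independent of $N$. Now a strand winding once around $\Pi_m$ equals, up to framing and $A\mapsto A^{-1}$,
\[
A^{2m}\,\Pi_m\otimes1+A^{-2}(A^{2m}-A^{-2m})\,(\Pi_m\otimes1)e_m(\Pi_m\otimes1),
\]
where $e_m$ is the Temperley--Lieb generator. Indeed, both act by $A^{2m}$ on the component of color $m+1$ and by $A^{-2m-4}$ on the component of color $m-1$. The first term is killed by $\Pi_{2j+2}$, and the second gives $\{m\}\mathsf Y_{j+1}$ up to $\doteq$. This proves \eqref{hook}.

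Use \eqref{hook} to replace all vertices of $\Gamma_k$ by hooks. By (S2),
\[
\theta(N,N,2j)\big(\{N\}\cdots\{N-j+1\}\big)^2
\]
is $(-1)^N\prod_{|l|\leq j}\{n+l\}$ times a nonzero factor independent of $N$. The $s$ circles bound disjoint discs below the plane. The $\nu$-th disc is met only by the $m_\nu$ hooks on its boundary circle, once each, and $\sum_\nu m_\nu=2|k|$. The identity on $m_\nu$ strands is a sum of skeins factoring through projectors $\Pi_{j_\nu}$, where $j_\nu\leq m_\nu$ and $j_\nu\equiv m_\nu\pmod2$. Removing the circles by (S1), we find
\[
Z_k(n)=(-1)^{bN}\,\frac{\sum_{j_1,\dots,j_s}\mu_{j_1,\dots,j_s}\prod_\nu\{n(j_\nu+1)\}}{\{n\}\prod_e\prod_{|l|\leq k_e}\{n+l\}},
\]
with coefficients $\mu$ that are independent of $n$ and holomorphic in $|A|>1$.

Put $y=v^n$ and $x=y^2$. The numerator is $y^{-2|k|-s}$ times a polynomial in $x$ of degree at most $2|k|+s$ that vanishes at $x=1$. The denominator is $\pm y^{-2|k|-c-1}(1-x)$ times the denominator in \eqref{G}. This gives \eqref{G}. The substitution $y\mapsto1/y$ changes the quotient at most by a sign, which gives the symmetry.

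Finally, $J_n$ is the bracket of $D$ colored $N$, divided by $d_N$ and by the framing factor $((-1)^NA^{N(N+2)})^{c-2c_-}$. So \eqref{exp} follows from (S3) and \eqref{norm}.
\end{proof}

To estimate $\langle\Gamma_k\rangle$, we write it as a contraction of tensors. Let each strand carry $\C^2$ with basis $X,Y$. Represent a cup by $iA(X\otimes Y-vY\otimes X)$ and a cap by its transpose. This is Kauffman's matrix model of the bracket, in which reflection in a horizontal line is transposition.

Define $P:(\C^2)^{\otimes m}\to\C^{m+1}$ as follows. A word with $j$ letters $Y$, in which $\iota$ pairs of letters have a $Y$ before an $X$, is sent to $v^{j(m-j)/2-\iota}$ times the $j$-th basis vector. Then $PP^{\mathsf T}$ is the diagonal matrix $W$ with entries $\qb mj$. The kernel of $P$ is spanned by the vectors with a cup in two adjacent places. The projector $\Pi_m$ is symmetric, kills this kernel, and satisfies $P\Pi_m=P$. Therefore
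\begin{equation}\label{JW}
\Pi_m=P^{\mathsf T}W^{-1}P.
\end{equation}
Draw the arcs of the vertex in (S2) with all three legs pointing upwards, and apply $P$ to each leg. Denote the entries of the resulting tensor by $t_a$, where $a=(a_1,a_2,a_3)$ and $0\leq a_\nu\leq N_\nu$. By \eqref{JW},
\begin{equation}\label{theta}
\sum_at_a^2\prod_{\nu=1}^3\qb{N_\nu}{a_\nu}^{-1}=\theta(N_1,N_2,N_3).
\end{equation}

\begin{lem}\label{prod}
Put $w_1:=v^{2-\alpha+(\beta+\gamma)/2}z_1/z_2$ and $w_2:=v^{2-\beta+(\alpha+\gamma)/2}z_2/z_3$. Then
\[
I(z):=\sum_at_az^a=(iA)^Sv^{-\alpha\beta/2}z_2^\alpha z_3^{\beta+\gamma}\,(w_1;q)_\alpha(w_2;q)_\beta(q^{-1-\gamma}w_1w_2;q)_\gamma.
\]
\end{lem}

\begin{proof}
In a bundle of $\alpha$ nested cups, the right word is the reversed complement of the left word, so both have the same $\iota$. Summing over left words with $j$ letters $Y$ thus gives the weight $(iA)^\alpha(-v)^j\qb\alpha j$. Concatenating words of lengths $m,m'$ with $j,j'$ letters $Y$ contributes a further factor $v^{(mj'-m'j)/2}$.

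Let $j_1,j_2,j_3$ count the letters $Y$ at the left ends of the bundles $\alpha,\beta,\gamma$. Then $a=(j_3+j_1,\ \alpha-j_1+j_2,\ \beta-j_2+\gamma-j_3)$, and the three concatenations contribute
\[
v^{\left(-\alpha\beta+j_1(\beta+\gamma)+j_2(\alpha+\gamma)-j_3(\alpha+\beta)\right)/2}.
\]
It remains to apply the $q$-binomial theorem $\sum_j\qb\alpha j(-y)^j=(v^{1-\alpha}y;q)_\alpha$ three times.
\end{proof}

We need estimates in two settings.
\begin{itemize}
\item[(I)] We have $0<|q|\leq\rho$ for a fixed $\rho<1$, on which constants may depend. Here we put $M:=|q|^{-n}$ and $p:=1$.
\item[(II)] We have $q=\zeta e^{-h}$. Here we put $M:=h^{-1}|q|^{-n}$.
\end{itemize}
In both settings let $Q:=|q|^{p^2}$. Write $U\pl V$ if $U\leq M^CV$, and $U\approx V$ if $U\pl V\pl U$. Constants, $n$, $|q|^{O(n)}$, and $|[m]|$ for $1\leq m=O(n)$ are all $\approx1$.

We compare products in base $q$ with products in the real base $Q$ by means of
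\begin{equation}\label{fact}
\prod_{r=0}^{p-1}(1-w\zeta^r)=1-w^p.
\end{equation}
Jang and L\"obrich (\cite{jl}, Section 4.2) use this grouping of factors to evaluate the mock theta function $g_3$ at roots of unity. Its summands have denominators similar to those in \eqref{G}.

\begin{lem}\label{comp}
Let $m,\tilde m\geq0$ be integers, with $m=\tilde m$ in setting \textup{(I)} and $m=p\tilde m+O(1)$ in setting \textup{(II)}. Then $|(q;q)_m|\approx(Q;Q)_{\tilde m}$. Moreover, $|(w;q)_m|\pl|(\tilde w;Q)_{\tilde m}|$ whenever $0<|w|\pl1$ and
\begin{itemize}
\item in setting \textup{(I)}, $|\tilde w|=|w|$ and $\operatorname{Re}\tilde w\leq0$;
\item in setting \textup{(II)}, $\tilde w/w^p$ is real and equal to $1+O(h)$, and $1\pl\operatorname{dist}(\arg\tilde w,2\pi\Z)$.
\end{itemize}
\end{lem}

\begin{proof}
In setting (I), $|(q;q)_m|$ and $(Q;Q)_m$ lie between positive constants, and
\[
|(w;q)_m|\leq(-1;\rho)_\infty^2\prod_{l<m}\max(1,|w|Q^l)\leq(-1;\rho)_\infty^2\,|(\tilde w;Q)_m|.
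\]

In setting (II), put $\varphi_r(t):=\log\max(|1-w\zeta^re^{-t}|,h)$ for $t\geq-1$. This function is $O(\log M)$ and has at most two intervals of monotonicity. So the sum of $\varphi_r(lh)$ over $0\leq l<m$ with $l\equiv r\pmod p$ equals $(ph)^{-1}\int_0^{mh}\varphi_r+O(\log M)$. Dropping the truncation at $h$ changes the integral by $O(h)$, because $|1-w\zeta^re^{-t}|\geq|1-|w|e^{-t}|$. Summing over $r$ and using \eqref{fact}, we get
\[
\sum_{l<m}\log\max(|1-wq^l|,h)=\frac1{ph}\int_0^{mh}\log|1-w^pe^{-pt}|\,dt+O(\log M).
\]
For the same reasons, moving an endpoint of the integral by $O(h)$ changes the right side by $O(\log M)$.

Now apply this formula with $(\zeta,h,w,m)$ replaced by $(1,p^2h,\tilde w,\tilde m)$. After rescaling and translating $t$, we obtain the same right side up to such a move of the endpoints. Hence the two truncated products are $\approx$. In each product the truncation affects only $O(1)$ factors, so it can be removed if every factor has absolute value at least $M^{-C}$. This holds for $(q;q)_m$, $(Q;Q)_{\tilde m}$, and $(\tilde w;Q)_{\tilde m}$. For $(w;q)_m$, removing the truncation only decreases the product. Both claims follow, the first with $w=q$ and $\tilde w=Q$.
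\end{proof}

\begin{prop}\label{bound}
In both settings, $|G_k(q^n)|\leq M^C$ for all $k$ and all $n\geq\kappa$.
\end{prop}

\begin{proof}
We first show that every vertex with colors at most $2N$ satisfies
\begin{equation}\label{CG}
|t_a|^2\pl|\theta(N_1,N_2,N_3)|\prod_\nu\left|\qb{N_\nu}{a_\nu}\right|.
\end{equation}
We mark with a tilde the data of the vertex with bundles $\lfloor\alpha/p\rfloor$, $\lfloor\beta/p\rfloor$, $\lfloor\gamma/p\rfloor$ at the real parameter $A=Q^{-1/4}$. For that vertex all terms in \eqref{theta} have the same sign, so \eqref{CG} holds with $\leq$ in place of $\pl$.

Choose integers $0\leq\tilde a_\nu\leq\tilde N_\nu$ with $a_\nu=p\tilde a_\nu+O(1)$, taking $\tilde a=a$ in setting (I). We have $|\{1\}\cdots\{m\}|=|q|^{-m(m+1)/4}|(q;q)_m|$. Thus Lemma \ref{comp} and (S2) give
\begin{equation}\label{same}
|\theta|\approx|\tilde\theta|,\qquad\left|\qb{N_\nu}{a_\nu}\right|\approx\qb{\tilde N_\nu}{\tilde a_\nu}_Q.
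\end{equation}
The successive quotients of the sequence $j\mapsto\qb{\tilde N_\nu}{j}_Q$ decrease and are $\approx1$. So there is a radius $r_\nu\approx1$ for which $\qb{\tilde N_\nu}{j}_Qr_\nu^{2pj}$ is largest at $j=\tilde a_\nu$. On the torus $|\tilde z_\nu|=r_\nu^p$ we then have
\begin{equation}\label{torus}
|\tilde I(\tilde z)|^2\pl|\tilde\theta|\prod_\nu\qb{\tilde N_\nu}{\tilde a_\nu}_Qr_\nu^{2p\tilde a_\nu}.
\end{equation}

Next we choose $z$ on the torus $|z_\nu|=r_\nu$ such that $|I(z)|$ is at least half its maximum there, together with a matching point $\tilde z$ on the first torus.
\begin{itemize}
\item In setting (I), we take $\tilde z$ with $\arg\tilde w_1=\arg\tilde w_2=2\pi/3$.
\item In setting (II), Bernstein's inequality for trigonometric polynomials allows the arguments of $z$ to vary in a cube of side $1/(Cn)$. So we may assume that $p\arg w_1$, $p\arg w_2$, and their sum have distance at least $1/(C'n)$ from $2\pi\Z$. We take $\tilde z$ with $\arg\tilde w_1=p\arg w_1$ and $\arg\tilde w_2=p\arg w_2$. Since $q^p>0$, the arguments in the third Pochhammer symbol of Lemma \ref{prod} are then related in the same way.
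\end{itemize}
Lemma \ref{comp} now applies to all three Pochhammer symbols, and the monomials in front of them have absolute values that are $\approx$. Thus $|I(z)|\pl|\tilde I(\tilde z)|$. Cauchy's inequality gives $|t_a|\prod_\nu r_\nu^{a_\nu}\leq2|I(z)|$, and \eqref{CG} follows from \eqref{same} and \eqref{torus}.

Finally, fix a drawing of the graph underlying $\Gamma_k$ that is built from cups, caps, and vertices with upward legs. By \eqref{JW}, $\langle\Gamma_k\rangle$ is a contraction of the tensors $t_a\prod_\nu\qb{N_\nu}{a_\nu}^{-1/2}$, and it has $\pl1$ terms. Cups and caps are the case $\beta=\gamma=0$, so their entries are $\pl1$. Each rung has two vertices, and hence \eqref{CG} gives $|\langle\Gamma_k\rangle|\pl\prod_e|\theta(N,N,2k_e)|$. By \eqref{Z}, we conclude that $|G_k(q^n)|\approx|Z_k(n)|\pl1$.
\end{proof}

The last lemma of this section passes from the points $q^n$ to a small disc.

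\begin{lem}\label{lag}
Let $m\geq2$ be an integer with $\tau:=|q|^{(m-1)\kappa}\leq\frac12$. Put $d:=2|k|+s-1$ and $n_l:=m(\kappa+l)$. For $|x|\leq|q|^{n_d}$, we have
\[
|G_k(x)|\leq(d+1)\exp\Big(\frac C{1-|q|^m}+\frac{C\tau}{1-|q|}\Big)\max_{0\leq l\leq d}|G_k(q^{n_l})|,
\]
where $C$ depends only on $c$.
\end{lem}

\begin{proof}
For $|x|\leq|q|^{n_0}$, the logarithm of the absolute value of the denominator in \eqref{G} is $O(\tau/(1-|q|))$. We interpolate $B_k$ at the points $x_l=q^{n_l}$. Put $t=|q|^m$. For $|x|\leq|x_d|$ we have $|x-x_l|\leq|x_l|(1+t^{d-l})$, while $|x_j-x_l|\geq|x_l|(1-t^{|j-l|})$. So each Lagrange basis polynomial is bounded by $(-1;t)_\infty(t;t)_\infty^{-2}\leq e^{C/(1-t)}$.
\end{proof}

\section{Case-by-Case Analysis}

\subsection{Inside the unit disc}

\begin{proof}[Proof of Proposition \ref{stab}]
We work in setting (I), and fix $m\geq2$ with $\rho^{m-1}\leq\frac12$. Then $n_d=O(\kappa)$. Proposition \ref{bound} and Lemma \ref{lag} give $|G_k(x)|\leq|q|^{-C\kappa}$ for $|x|\leq|q|^{n_d}$. Hence $G_{k,j}:=[x^j]G_k$ satisfies $|G_{k,j}|\leq|q|^{-C(j+1)\kappa}$. Since $T(k)$ grows quadratically in $\kappa$, the series
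\begin{equation}\label{Phi}
\Phi_j:=\sum_k(-1)^{|k|}q^{T(k)}G_{k,j}
\end{equation}
converges locally uniformly. It is holomorphic in $A$ and bounded by a power of $1/|q|$ for $|q|\leq\rho$.

For all $n$ and $k$ we have
\[
\Big|\mathbf 1_{\kappa\leq n}\,G_k(q^n)-\sum_{j<L}G_{k,j}q^{nj}\Big|\leq|q|^{nL-C_L\kappa}.
\]
If $n>n_d$, this is Cauchy's estimate for the Taylor remainder. If $n\leq n_d$, then $n=O(\kappa)$, and we bound each term separately, using Proposition \ref{bound} for the first. Summing over $k$ and using \eqref{exp}, we obtain \eqref{stabeq}.

For fixed $q$, the estimate \eqref{stabeq} determines the numbers $\Phi_j$, so they do not depend on the choice of $A$. Thus $\Phi_j$ is holomorphic in $0<|q|<1$, with at most a pole at $0$. By \eqref{stabeq}, its Laurent series agrees with that of $q^{-nj}(\widehat J_n-\sum_{l<j}\Phi_lq^{nl})$ below order $n-C$. Induction on $j$ shows that its coefficients are integers.
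\end{proof}

\begin{proof}[Proof of Theorem \ref{main} \textup{(a)}]
For $f_K(x,q)$, fix $q$ and compare the asymptotic expansions of the two sides of the recurrence in powers of $q^n$. Next, each Taylor coefficient of $J_n(e^{-h})$ at $h=0$ is an even polynomial in $n$, as is visible from \eqref{hab} below. Hence the recurrence also holds for $n<-r$ if we put $J_{-n}:=J_n$. Letting $n\to-\infty$ gives the claim for $f_K(1/x,q)$.
\end{proof}

From now on, $q=\zeta e^{-h}$.

\subsection{Small colors}
By a theorem of Habiro \cite{hab}, there are $H_m\in\Z[q^{\pm1}]$ such that
\begin{equation}\label{hab}
J_n(q)=\sum_{m\geq0}H_m(q)(qx;q)_m(q/x;q)_m\qquad\text{for }x=q^n.
\end{equation}
The terms with $m\geq n$ vanish. Garoufalidis and L\^e \cite{gl1} proved that the exponents occurring in $H_m$ are $O(m^2)$, and that the absolute values of its coefficients sum to at most $C^{m+1}$. Their argument for small $nh$ at $\zeta=1$ extends to every $\zeta$ as follows.

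\begin{prop}\label{small}
For every knot there is $u>0$ such that, for every $L$,
\[
J_n(q)=\sum_{\ell<L}R_\ell(q^n)h^\ell+O(h^L)
\]
uniformly for $1\leq n\leq2u/h$. In particular, $J_n(q)=O(1)$ in this range.
\end{prop}

\begin{proof}
Let $U_m(x,\eta)$ be the $m$-th term of \eqref{hab} with $q$ replaced by $\zeta e^{-\eta}$. We consider complex $x$ and $\eta$ with $|x^p-1|<\delta$ and $|\eta|\leq\delta/(m+1)$, where $\delta$ is small. Then $|H_m(\zeta e^{-\eta})|\leq C^{m+1}$, with $C$ independent of $\delta$. All factors of the Pochhammer symbols are bounded by $3$, and at least $\lfloor m/p\rfloor$ of them are $O(\delta)$. So we can fix $\delta$ such that $U_m=O(2^{-m})$.

The coefficient $U_{m,\ell}(x)$ of $\eta^\ell$ is then $O_\ell((m+1)^\ell2^{-m})$. Thus $R_\ell^*:=\sum_mU_{m,\ell}$ is bounded and holomorphic for $|x^p-1|<\delta$. Put $u:=\delta/(4p)$. If $nh\leq2u$, then $x=q^n$ lies in this set, and every nonzero term of \eqref{hab} has $m+1\leq\delta/(2h)$. For all $m$ in that range, the Taylor remainder of order $L$ at $\eta=h$ is $O((m+1)^L2^{-m}h^L)$. The larger $m$ contribute $O(h^\infty)$ to $R_\ell^*$. This proves the estimate with $R^*_\ell$ in place of $R_\ell$.

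By Theorem \ref{loop}, it follows that $\sum_\ell(R_\ell-R^*_\ell)(\zeta^ne^{-nh})h^\ell=0$ in $\C[[h]]$ for each $n$. For $n\equiv r\pmod p$, the coefficient of each power of $h$ is a polynomial in $n$. The coefficients of these polynomials are the Taylor coefficients of the functions $(R_\ell-R^*_\ell)(\zeta^re^{-t})$ at $t=0$. Hence $R_\ell^*=R_\ell$.
\end{proof}

We fix this $u$ for the rest of the paper.

\subsection{Poles near the unit circle}
For $\sigma>0$, consider the star-shaped open set
\[
\Omega:=\big\{x\in\C:\ |x|<e^{-u/2},\ |\im x^{p/2}|<\sigma\big\}.
\]
It contains the compact set $\Sigma:=\{x:x^p\in[0,e^{-pu}]\}$, and $q^n\in\Sigma$ for all $n\geq u/h$. The following estimate is the central step of the proof.

\begin{prop}\label{key}
There are $\sigma>0$ and $0<\varepsilon\leq u/4$ such that, whenever $\kappa h\leq\varepsilon$, the function $G_k$ is holomorphic on $\Omega$ and satisfies $|G_k(x)|\leq h^{-C}e^{h\kappa^2/4}$ there.
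\end{prop}

\begin{proof}
The poles of $G_k$ are among the points $q^l$ with $|l|<\kappa$, and they have order at most $c$. They lie outside $\Omega$, on the $p$ rays where $x^p\geq0$. We first move them off these rays.

Put $\eta:=\Lambda\kappa h$, where $\Lambda\geq1$ is a constant to be chosen. We will take $\varepsilon\leq1/\Lambda$, so that $\eta\leq1$. For a large fixed integer $\nu$, define
\[
\Psi(x):=\prod_{|l|<\kappa}\Big(\frac{x^p-e^{-plh}}{x^p-e^{i\eta}e^{-plh}}\Big)^{c+1},\qquad V(x):=\Big(\frac{x^p}{(1+x^p)^2}\Big)^{\nu}\Psi(x)G_k(x).
\]
The rational function $V$ has no poles on the rays, and it vanishes at $0$ and $\infty$. Let $\|V\|$ be its maximum modulus on the rays, and note that $|\Psi|\leq1$ there. For $|n|<\kappa$ we have $V(q^n)=0$. For $|n|\geq\kappa$ we use Proposition \ref{bound} and the symmetry in Proposition \ref{rat}. If $\nu$ is large enough, this gives
\begin{equation}\label{samples}
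|V(q^n)|\leq h^{-C}\qquad\text{for all }n\in\Z.
\end{equation}

A branch of $y=x^{p/2}$ maps each sector between consecutive rays onto the upper half-plane. There $V$ has $O(\kappa)$ poles, counted with multiplicity, at the points $w=e^{i\eta/2}e^{-plh/2}$. Its only other possible pole is $w=i$, of order at most $2\nu$. Multiplying by the corresponding Blaschke factors and applying the maximum principle, we get
\begin{equation}\label{bla}
|V(x)|\leq\|V\|\prod_w\Big|\frac{y-\overline w}{y-w}\Big|\leq\|V\|\exp\Big(\sum_w\frac{2\im y\,\im w}{|y-w|^2}\Big).
\end{equation}
We apply this inequality twice.

First, let $\arg y$ be within $\eta/(4\kappa)=\Lambda h/4$ of $0$ or $\pi$. For $w\neq i$ we have
\[
|y-w|^2\geq4|yw|\sin^2(\eta/8),\qquad\im y\,\im w\leq|yw|\,\frac{\eta^2}{8\kappa}.
\]
So each such $w$ contributes $O(1/\kappa)$ to the sum in \eqref{bla}, and $w=i$ contributes $O(1)$. Therefore $|V(\zeta^re^{-t})|\leq C_0\|V\|$ for all $r$ and all complex $t$ with $|\im t|\leq\Lambda h/(2p)$, where $C_0$ is independent of $\Lambda$. By Cauchy's estimate, the derivative in $t$ is at most $2pC_0\|V\|/(\Lambda h)$ on the real line. On each ray, the points in \eqref{samples} have spacing $ph$ in $t$. Hence
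\[
\|V\|\leq h^{-C}+2p^2C_0\Lambda^{-1}\|V\|.
\]
We fix $\Lambda\geq4p^2C_0$ and conclude that $\|V\|\leq2h^{-C}$.

Second, let $x\in\Omega$. Then $|y|<e^{-pu/4}$, while $e^{-pu/8}\leq|w|\leq e^{pu/8}$. So the sum in \eqref{bla} is $O(1+\kappa\eta\sigma)$. To bound $\Psi$ from below, let $t=e^{-plh}$ and $0\leq\phi\leq\eta$. Since $|\im x^p|\leq2\sigma$, we have
\[
\frac{\partial}{\partial\phi}\log|x^p-e^{i\phi}t|=-\frac{t\,\im(x^pe^{-i\phi})}{|x^p-e^{i\phi}t|^2}=O(\sigma+\eta).
\]
Thus $\log|\Psi(x)|=O(\kappa\eta(\sigma+\eta))$. Altogether,
\[
|x|^{p\nu}|G_k(x)|\leq h^{-C}\exp\big(C_1\Lambda(\sigma+\Lambda\varepsilon)h\kappa^2\big)\qquad(x\in\Omega),
\]
with $C_1$ independent of $\sigma$ and $\varepsilon$. We choose these two numbers so small that $C_1\Lambda(\sigma+\Lambda\varepsilon)\leq\frac14$. This proves the claim outside a fixed small disc about $0$, and the maximum principle extends it to that disc.
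\end{proof}

Since $|q|^{T(k)}\leq e^{-h\kappa(\kappa-1)/2}$, the truncated sum
\[
\Phi^*(x):=\sum_{k:\,\kappa h\leq\varepsilon}(-1)^{|k|}q^{T(k)}G_k(x)
\]
is holomorphic on $\Omega$ and satisfies
\begin{equation}\label{poly}
|\Phi^*(x)|\leq h^{-C}\qquad(x\in\Omega).
\end{equation}

\subsection{The remaining terms}

\begin{lem}\label{rest}
We have $\widehat J_n(q)=\Phi^*(q^n)+O(h^\infty)$ uniformly for $n\geq u/h$. For each $j$, we have $\Phi_j(q)=[x^j]\Phi^*(x)+O(h^\infty)$.
\end{lem}

\begin{proof}
If $n\geq u/h$, then every term of $\Phi^*$ occurs in \eqref{exp}. By \eqref{exp} and \eqref{Phi}, it therefore suffices to bound the terms with $\kappa h>\varepsilon$. For these we apply Lemma \ref{lag} with a large fixed $m$. We have $\tau\leq e^{-(m-1)\varepsilon}$. So for small $h$, the argument of the exponential in that lemma is at most
\[
\frac{2C}h\Big(\frac1m+e^{-(m-1)\varepsilon}\Big)\leq\frac{\varepsilon^2}{4h}\leq\frac{h\kappa^2}4.
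\]
As $n_d=O(\kappa)$, Proposition \ref{bound} now gives
\[
|G_k(x)|\leq h^{-C}e^{Ch\kappa+h\kappa^2/4}\qquad\text{for }|x|\leq|q|^{n_d}.
\]
For $x=q^n$ with $\kappa\leq n\leq n_d$, the same bound follows directly from Proposition \ref{bound}. By Cauchy's inequality it also holds for $G_{k,j}$, with $C$ depending on $j$. Both errors are thus at most
\[
h^{-C}\sum_{\kappa>\varepsilon/h}\kappa^ce^{Ch\kappa-h\kappa^2/4}=O(h^\infty).\qedhere
\]
\end{proof}

\subsection{Continuation in the color}
The ranges of Proposition \ref{small} and Lemma \ref{rest} overlap. The next lemma carries an estimate from the overlap to all of $\Omega$.

\begin{lem}\label{spread}
For every compact $\Omega'\subset\Omega$ there is $\lambda>0$ with the following property. Let $L>0$, and let $E_h$ be holomorphic functions on $\Omega$ with $E_h=O(1)$. Suppose that $E_h(e^{-nh})=O(h^L)$ uniformly for multiples $n$ of $p$ with $u\leq nh\leq2u$. Then $E_h=O(h^{\lambda L})$ on $\Omega'$.
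\end{lem}

\begin{proof}
Fix an interval $[x_0,x_0+r]\subset[e^{-2u},e^{-u}]$ such that the disc $|x-x_0|\leq10r$ lies in $\Omega$. Put $m:=\lceil\frac L5\log\frac1h\rceil$. The given points have spacing $O(h)$, so we can select $m$ of them in this interval with mutual distances at least $r/(2m)$. For $|x-x_0|\leq r$, the polynomial interpolating $E_h$ at these points is bounded by
\[
O(h^L)\sum_{j=0}^{m-1}\frac{(4m)^{m-1}}{j!\,(m-1-j)!}=O\big(h^L(8e)^m\big).
\]
By Hermite's formula on the circle $|x-x_0|=10r$, the interpolation error is $O((2/9)^m)$. Both quantities are $O(h^{L/5})$. Hadamard's three circles theorem, applied along finitely many chains of discs in $\Omega$, now gives the claim, with $\lambda$ depending only on these discs.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} \textup{(b)} and Theorem \ref{unif}]
Let $D$ be positive. Then $J_n=q^{g(n-1)}\widehat J_n$, and we put $f^*(x):=(x/q)^g\Phi^*(x)$. The poles of all $R_\ell$ lie in the finite set $\mathcal P:=\{0\}\cup\{x:\Delta(x^p)=0\}$. Given $L$, choose a polynomial $P_L$ with zeros only in $\mathcal P$ that clears the denominators of $R_0,\dots,R_{L-1}$. With the constant $C$ of \eqref{poly}, set
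\[
E_h(x):=h^CP_L(x)\Big(f^*(x)-\sum_{\ell<L}R_\ell(x)h^\ell\Big).
\]
By \eqref{poly}, Proposition \ref{small}, and Lemma \ref{rest}, these functions satisfy the hypotheses of Lemma \ref{spread}. So the expression in parentheses is $O(h^{\lambda L-C})$ on any given compact subset of $\Omega\setminus\mathcal P$. Neither $\lambda$ nor $C$ depends on $L$. Applying this with a larger value of $L$ and discarding the additional terms, we find that
\begin{equation}\label{final}
f^*(x)=\sum_{\ell<L}R_\ell(x)h^\ell+O(h^L)
\end{equation}
for every $L$, locally uniformly on $\Omega\setminus\mathcal P$.

The function $x^{-g}f^*(x)$ is holomorphic on $\Omega$. Divide \eqref{final} by $x^g$ and compare Laurent coefficients on small circles around the points of $\mathcal P\cap\Omega$. This shows that every $x^{-g}R_\ell(x)$ is holomorphic on $\Omega$. By the maximum principle, \eqref{final} then holds on all compact subsets of $\Omega$, with error $O(|x|^gh^L)$.

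Taking Taylor coefficients at $0$ and using Lemma \ref{rest} proves Theorem \ref{main} (b). Setting $x=q^n\in\Sigma$ and using Lemma \ref{rest} again proves Theorem \ref{unif} for $n\geq u/h$. The smaller colors are covered by Proposition \ref{small}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{van}]
For $u\leq nh\leq2u$, Proposition \ref{small} and \eqref{norm} give
\[
\widehat J_n(q)=O\big(e^{-c_-u^2/(2h)}\big)=O(h^\infty).
\]
By \eqref{poly} and Lemma \ref{rest}, we can apply Lemma \ref{spread} to $h^C\Phi^*$ for every $L$. Hence $\Phi^*=O(h^\infty)$ on a disc about $0$. The second part of Lemma \ref{rest} completes the proof.
\end{proof}

\subsection{Further questions}
Replacing $q$ by $1/q$ gives the analogue of Theorem \ref{main} for negative knots, with series that converge outside the unit disc. It does not give a series inside the disc for these knots. More generally, Theorem \ref{van} shows that the stability series of an $A$-adequate diagram with a negative crossing can never serve in Conjecture \ref{gmcon}. For an arbitrary diagram one could expand each crossing around its Seifert smoothing instead. The quadratic part of the exponent $T(k)$ is then no longer positive definite, and it is natural to ask whether the resulting divergent sum has a regularization with the expected radial limits.

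\begin{thebibliography}{99}
\bibitem{arm} C. Armond, \emph{The head and tail conjecture for alternating knots}, Algebr. Geom. Topol. 13 (2013).
\bibitem{bg} D. Bar-Natan and S. Garoufalidis, \emph{On the Melvin--Morton--Rozansky conjecture}, Invent. Math. 125 (1996).
\bibitem{cgp} F. Costantino, S. Gukov, and P. Putrov, \emph{Non-semisimple TQFT's and BPS $q$-series}, arXiv:2107.14238.
\bibitem{cr} P. Cromwell, \emph{Homogeneous links}, J. London Math. Soc. (2) 39 (1989).
\bibitem{gl1} S. Garoufalidis and T. T. Q. L\^e, \emph{Asymptotics of the colored Jones function of a knot}, Geom. Topol. 15 (2011).
\bibitem{gl2} S. Garoufalidis and T. T. Q. L\^e, \emph{Nahm sums, stability and the colored Jones polynomial}, Res. Math. Sci. 2 (2015).
\bibitem{gw} S. Garoufalidis and C. Wheeler, \emph{A lift of the colored Jones polynomial of a knot}, arXiv:2603.01619.
\bibitem{ghn} S. Gukov, P.-S. Hsin, H. Nakajima, S. Park, D. Pei, and N. Sopenko, \emph{Rozansky--Witten geometry of Coulomb branches and logarithmic knot invariants}, J. Geom. Phys. 168 (2021).
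\bibitem{gm} S. Gukov and C. Manolescu, \emph{A two-variable series for knot complements}, Quantum Topol. 12 (2021).
\bibitem{hab} K. Habiro, \emph{A unified Witten--Reshetikhin--Turaev invariant for integral homology spheres}, Invent. Math. 171 (2008).
\bibitem{jl} M.-J. Jang and S. L\"obrich, \emph{Radial limits of the universal mock theta function $g_3$}, Proc. Amer. Math. Soc. 145 (2017).
\bibitem{lic} W. B. R. Lickorish, \emph{An Introduction to Knot Theory}, Springer, 1997.
\bibitem{mas} G. Masbaum, \emph{Skein-theoretical derivation of some formulas of Habiro}, Algebr. Geom. Topol. 3 (2003).
\bibitem{mv} G. Masbaum and P. Vogel, \emph{$3$-valent graphs and the Kauffman bracket}, Pacific J. Math. 164 (1994).
\bibitem{osss} P. Orland, L. San Mart\'in Su\'arez, T. Saunders-A'Court, and J. Svoboda, \emph{Quantum invariants and fiberedness}, arXiv:2512.23700.
\bibitem{os} R. Osburn and M. Storzer, \emph{Arborescent links and modular tails}, arXiv:2504.18060.
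\bibitem{p1} S. Park, \emph{Large color $R$-matrix for knot complements and strange identities}, arXiv:2004.02087.
\bibitem{p2} S. Park, \emph{Inverted state sums, inverted Habiro series, and indefinite theta functions}, arXiv:2106.03942.
\bibitem{roz} L. Rozansky, \emph{The universal $R$-matrix, Burau representation, and the Melvin--Morton expansion of the colored Jones polynomial}, Adv. Math. 134 (1998).
\bibitem{wil} S. Willetts, \emph{A unification of the ADO and colored Jones polynomials of a knot}, Quantum Topol. 13 (2022).
\end{thebibliography}

\end{document}
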